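# Expanding horocycles in orbit closures without rel, and Mirzakhani's twist torus conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Forni's conjecture on expanding horocycles for every orbit closure of translation surfaces without rel. This gives exact quadratic asymptotics for every surface in $\mathcal H(2g-2)$ and for billiards in every rectilinear polygon. It also proves Mirzakhani's twist torus conjecture.

## 1. Introduction

Let $G=\mathrm{SL}_2(\mathbb R)$ act on a stratum of unit-area translation surfaces. Write
$$a_t=\begin{pmatrix}e^t&0\\0&e^{-t}\end{pmatrix},\qquad u_s=\begin{pmatrix}1&s\\0&1\end{pmatrix},\qquad u^-_s=\begin{pmatrix}1&0\\s&1\end{pmatrix}.$$
Let $k_s$ be rotation by $s$, and put $U=\{u_s\}$ and $P=\{a_tu_s\}$.

Every orbit closure $\mathcal M$ is locally linear in period coordinates and carries a canonical invariant probability measure $\mu_{\mathcal M}$ [EM, EMM]. Forni conjectured that the images under $a_t$ of horocycle arcs, circle arcs and $U$-invariant probability measures converge as $t\to\infty$ [Fo2, Conjecture 1.4]. By [EMa], this would give exact quadratic asymptotics for periodic trajectories on every translation surface.

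**Previous results.**

- For arbitrary surfaces, convergence holds after averaging in $t$ (Eskin–Mirzakhani–Mohammadi [EMM]), and outside a set of times of zero density (Forni [Fo2]).
- Exact asymptotics hold for almost every surface [EMa, NRW].
- Convergence of circles and exact asymptotics hold for Veech surfaces [Ve], their branched covers [EMS, EMWM], the eigenform loci in genus two [BSW], and rank one loci of rel dimension one [CWY].

The loci in the last item all have rank one. To our knowledge, convergence for every surface was not known in any orbit closure of higher rank.

We say that $\mathcal M$ has **no rel** if the map from relative to absolute cohomology is injective on its tangent space. This property passes to smaller orbit closures.

**Theorem 1.** Let $x$ be a translation surface whose orbit closure $\mathcal M$ has no rel. For every interval $I$ and every $\varphi\in C_c(\mathcal M)$,
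$$\lim_{t\to\infty}\frac1{|I|}\int_I\varphi(a_tu_sx)\,ds=\lim_{t\to\infty}\frac1{|I|}\int_I\varphi(a_tk_sx)\,ds=\int\varphi\,d\mu_{\mathcal M}.$$
Moreover, $a_t\sigma\to\int\mu_{\overline{Gy}}\,d\sigma(y)$ for every $U$-invariant probability measure $\sigma$ on $\mathcal M$.

**Corollary 2.** On such a surface, the number of cylinders of length at most $R$ is asymptotic to $c\pi R^2$, where $c$ is the Siegel–Veech constant of $\mathcal M$. The same holds for saddle connections. This applies to:

- every surface in $\mathcal H(2g-2)$, in every genus;
- the unfolding of every rational polygon whose angles $p\pi/q$, in lowest terms, all have $q$ even. This includes all rectilinear polygons, with arbitrary side lengths.

Fix a pants decomposition of a closed surface of genus $g\ge2$. The twist torus $\mathbb T(L)$ consists of the hyperbolic surfaces on which all its curves have length $L$. Mirzakhani conjectured the following statement. Calderon and Farre [CF] proved it for $\log L$ outside a set of zero density.

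**Corollary 3.** As $L\to\infty$, the uniform probability measure on $\mathbb T(L)$ converges to $b_g^{-1}B\,d\mathrm{vol}_{WP}$. Here $B$ is the Thurston volume of the unit ball of measured laminations, and $b_g=\int B\,d\mathrm{vol}_{WP}$.

We do not treat orbit closures with rel, where Forni's conjecture remains open in general.

**Method.** Sanchez [Sa], adapting an argument of Venkatesh [Ven], showed that nearly full dimension, horocycle averaging and the spectral gap together force equidistribution in $\mathcal M$. We apply this idea to a limit measure of expanding horocycles (§7). The main task is to show that such a measure has full dimension.

As in [LM, BH], we first obtain a little dimension (§3) and then increase it (§§4–6). We need no closing lemma and no discretized projection theorem. The main new tool is a convexity property of Gaussian-channel information for scale-invariant random measures (Lemma 5.2).

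Sceneries go back to Furstenberg and Hochman [Ho]. The passage from product structure to invariance follows the high entropy method [EK], and the comparison of stable and unstable entropy is modelled on the last step of [EM].

## 2. Preliminaries

We pass to a finite manifold cover of the stratum and replace $\mathcal M$ by the manifold properly immersed onto it (see [SY]). It suffices to prove convergence there. Put $\mu=\mu_{\mathcal M}$, $X=\mathbb R_{>0}\mathcal M$ and $d=\dim_{\mathbb R}X$. Functions on $\mathcal M$ are extended to $X$ by scale invariance.

Since there is no rel, the tangent space is $V_y=\mathbb R^2\otimes\mathcal T_y$ with $\mathcal T_y$ a subspace of absolute cohomology. This subspace is symplectic and invariant under the Hodge star [AEM, Fi]. In particular, $X$ has a flat $G$-invariant volume, denoted $\mathrm{vol}$.

Let $H_y\subset\mathcal T_y$ be the symplectic complement of the tautological plane. There is an equivariant splitting
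$$V_y=V_y^0\oplus V_y^\perp,\qquad V_y^0=\{Yy:Y\in M_2(\mathbb R)\},\qquad V_y^\perp=\mathbb R^2\otimes H_y=H_y^+\oplus H_y^-.$$
On $V^\perp$ we have $a_t(v^+,v^-)=(e^tv^+,e^{-t}v^-)$ and $u_s(v^+,v^-)=(v^++sv^-,v^-)$.

If $H=0$, then $\mathcal M$ is a finite-volume quotient of $G$, and Theorem 1 is classical. We therefore assume $d\ge8$.

### Quoted results

**(F1)** [EM, EMM] There are countably many orbit closures. Every ergodic $P$-invariant probability measure is $\mu_{\mathcal N}$ for one of them.

**(F2)** [EMM, Proposition 2.13; EMa; At] Let $\mathcal N\subsetneq\mathcal M$ be an orbit closure or the empty set. There are a constant $b$ and a function $f_{\mathcal N}:\mathcal M\setminus\mathcal N\to[1,\infty)$ with the following properties. Its sublevel sets are relatively compact in $\mathcal M\setminus\mathcal N$, and $f_{\mathcal N}(gy)\le C\|g\|^Cf_{\mathcal N}(y)$. For each $\epsilon>0$ and all large $t$,
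$$\int_0^1f_{\mathcal N}(a_tu_sy)\,ds\le\epsilon f_{\mathcal N}(y)+b\quad\text{for all }y.$$
The references use circles. This form follows because $a_tu_s$ differs from $a_tk_{\pm\arctan s}$ by a bounded left factor. The function $f=f_\emptyset$ can be taken continuous.

**(F3)** [AGY; AG, §5] Put $\|v\|_y=\sup_\gamma|v(\gamma)|/|y(\gamma)|$, with the supremum over saddle connections. The map $v\mapsto y+v$ is defined for $\|v\|_y\le1/2$, and there the norms at $y$ and $y+v$ differ by a factor at most 2. Also $\|gv\|_{gy}\le\|g\|\|g^{-1}\|\|v\|_y$. For a matrix $Y$ acting within $V_y$, we have $\|Yv\|_y\le\|Y\|\|v\|_y$ and $\|Yy\|_y=\|Y\|$.

**(F4)** [Fo1, §2] There is a continuous function $\Lambda<1$ such that the Hodge norm of $w\in H_y\setminus\{0\}$ satisfies $\left|\frac d{dt}\log|w|_{a_ty}\right|\le\Lambda(a_ty)$.

**(F5)** [EFW, Theorem 1.2] The algebraic hull of the cocycle on $H$ is $\mathrm{Sp}(H)$. Thus every measurable $G$-invariant subbundle of $\mathrm{End}(H)$ is almost everywhere $\mathrm{Sp}(H_y)$-invariant.

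**(F6)** [AGY, AG] The representation $L^2(\mu)$ has a spectral gap. Hence $\mu$ is $U$-ergodic, and there is $\kappa_0>0$ such that for $\varphi\in C_c^\infty(\mathcal M)$,
$$\Big\|\frac1T\int_0^T\varphi\circ u_s\,ds-\mu(\varphi)\Big\|_2^2\le C_\varphi T^{-\kappa_0}.$$

### Charts

Let $B_y(r)\subset V_y$ be the closed ball of radius $r$. Put
$$D_y(r)=y+(B_y(r)\cap V_y^\perp),\qquad\Omega_r=\{g\in\mathrm{GL}_2^+(\mathbb R):\|g-1\|\le r\}.$$
Haar measure on $\mathrm{GL}_2^+(\mathbb R)$ is written $|\cdot|$, so that $|\Omega_r|=\mathrm{const}\cdot r^4(1+O(r))$.

For $v\in V^\perp_y$ we have $g(y+v)=y+((g-1)y+gv)$, and the two components determine $g$ and $v$. So $(g,z)\mapsto gz$ is injective on $\Omega_r\times D_y(r)$ whenever $v\mapsto y+v$ is injective on $B_y(3r)$.

**Lemma 2.1.** Let $r(y)=C_0^{-1}f(y)^{-C_0}$, with $C_0$ large.

1. The map $v\mapsto y+v$ is injective on $B_y(3r(y))$.
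2. The projections onto $V_y^0$ and $V_y^\perp$ have norm at most $1/r(y)$. On $V^\perp_y$, the area-normalized Hodge norm and $\|\cdot\|_y$ differ by a factor at most $1/r(y)$.
3. The points with $f\le R$ and area in $[1,e^2]$ can be covered by $CR^C\epsilon^{-d}$ balls of radius $\epsilon\le1/10$.

*Proof.* By (F2), if $f(y)>4b$ then a bounded element of $G$ halves $f(y)$. So some $g$ with $\|g\|\le Cf(y)^C$ moves $y$ into $\{f\le4b\}$. On that set the statements hold by compactness. Transport them by $g^{-1}$, which distorts both norms polynomially. For (3), also use a net of polynomial size in $\{\|g\|\le CR^C\}$. ∎

Decomposing $v=Yy+v^\perp$ gives
$$y+B_y(\delta)\subset\Omega_{\delta'}D_y(\delta')\qquad\text{if }\delta':=2\delta/r(y)\le1/10.\tag{2.1}$$

### Reduction to a uniqueness theorem

Call a $U$-invariant probability measure $\nu$ on $\mathcal M$ *admissible* if $\sup_{t\in\mathbb R}\int f\,d(a_t\nu)<\infty$ and, for every orbit closure $\mathcal N\subsetneq\mathcal M$, the family $(a_t\nu)_{t\in\mathbb R}$ is tight in $\mathcal M\setminus\mathcal N$.

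**Theorem 4.** The only admissible measure is $\mu$.

*Proof of Theorem 1 from Theorem 4.* Moving $x$ by $P$, we may assume $I=[0,1]$. Put $\sigma_t=\int_0^1\delta_{a_tu_sx}\,ds$. By (F2), $\limsup_t\int f_{\mathcal N}\,d\sigma_t<\infty$ for every $\mathcal N$. If $\sigma_{t_k}\to\nu$ with $t_k\to\infty$, then $\nu$ is $U$-invariant and $a_t\nu=\lim\sigma_{t_k+t}$. So $\nu$ is admissible, and $\sigma_t\to\mu$.

For small $s$, write $k_s=p_su_{\pm\tan s}$ with $p_s$ lower triangular. Then $a_tp_sa_{-t}=1+O(s)$ for $t\ge0$. Cutting a circle arc into short pieces gives the second limit.

The last assertion follows from $\sigma=\int_0^1u_s\sigma\,ds$ and dominated convergence. ∎

From now on, $\nu$ is a fixed admissible measure. Constants may depend on it.

**Lemma 2.2.** As $|I|\to\infty$, we have $|I|^{-1}\int_Ia_t\nu\,dt\to\mu$. Also, $a_{t_k}\nu\to\mu$ for some sequence $t_k\to-\infty$.

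*Proof* (as in [Fo2]). Any limit of the averages is a $P$-invariant probability measure vanishing on each $\mathcal N$. By (F1) it is $\mu$. Thus any limiting distribution of the random measure $a_t\nu$, with $t$ uniform in $[-T,0]$, has barycentre $\mu$. Since $\mu$ is $U$-ergodic, that distribution is the point mass at $\mu$. ∎

Define probability measures on $X$ by
$$\nu_t=\int_0^1\!\!\int_0^1(e^{\tau'}a_{t+\tau})_*\nu\,d\tau\,d\tau',\qquad\lambda_t=\int_0^1u_s^-\nu_t\,ds.$$
Then $\nu_t=a_t\nu_0$, and $\nu_t$ is $U$-invariant.

**Lemma 2.3.** There are $c_1,c_2\in(0,1)$ such that, for all $t$ and all $l\ge1$, the following hold outside a set of $\lambda_t$-measure at most $Ce^{-c_2l}$:
$$r(y),\ r(a_ly)\ge e^{-c_1l/100},$$
$$\|a_lv\|\ge e^{c_1l}\|v^+\|\quad\text{and}\quad\|a_lv\|\ge e^{-(2-c_1)l}\|v\|\qquad(v\in V_y^\perp).$$
We call such points *$l$-regular*.

*Proof.* Take $l_0$ large with $q=e^{2l_0}\in\mathbb N$. Let $y_j$ be the Markov chain starting at $y$ with steps $a_{l_0}u_{i/q}$, where $i$ is uniform in $\{0,\dots,q-1\}$. If these $i$ are the base $q$ digits of $s$, then $a_{jl_0}u_sy\in u_{[0,1]}y_j$.

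By (F2), $\mathbb E f(y_1)\le f(y)/4+b'$ for some $b'\ge1$. Let $N_j$ count the visits to $\{f\le4b'\}$ before time $j$. Then $2^j(4b')^{-N_j}f(y_j)$ is a supermartingale. Hence $\mathbb P(N_j\le cj)\le f(y)e^{-cj}$ for small $c>0$.

Integrate against $\nu_t$ and use $U$-invariance. Outside an exponentially small set, the path $(a_\tau y)_{0\le\tau\le l}$ spends a definite fraction of its time in a fixed sublevel set of $f$. The same then holds for $u_s^-y$ with $0\le s\le1$. By (F4), Hodge norms on $H$ change along such a path by a factor at most $e^{(1-2c_1)l}$.

The bounds on $r$ follow from Markov's inequality for $f$. Lemma 2.1(2) now gives the remaining inequalities. ∎

## 3. Initial dimension

The $\mathrm{GL}_2^+$-orbits have dimension 4. We show that the measures $\nu_t$ have uniformly larger dimension.

**Proposition 3.1.** There is $\beta>0$ such that
$$\sup_t\nu_t\big\{y:\nu_t(y+B_y(e^{-n}))\ge e^{-(4+\beta)n}\big\}\to0\qquad(n\to\infty).$$

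In this section, distances between measures are in total variation.

We have $\lambda_t=\phi*a_t\nu$, where $\phi$ is the law of $u_s^-e^{\tau'}a_\tau u_{s'}$ with all four parameters uniform in $[0,1]$. This law has a smooth density on a compact domain with piecewise smooth boundary. Therefore $\|g\lambda_t-\lambda_t\|\le C\|g-1\|$.

Replacing $\phi$ by large multiples of Haar measure on large compact sets gives measures $\lambda_t^*$ and $\lambda_t^{**}$ of bounded mass such that
$$g\lambda_t\le\lambda_t^*\quad(g\in\Omega_{1/2}),\qquad u_s\lambda_t^*\le\lambda_t^{**}\quad(0\le s\le1).$$

For $r\le r(z)$, $A\subset D_z(r)$ and $\Omega\subset\Omega_{r/3}$, we have
$$\lambda_t(\Omega A)\le Cr^{-4}|\Omega|\,\lambda_t^*(\Omega_rA).\tag{3.1}$$
To see this, integrate $\lambda_t(\Omega A)\le\lambda_t^*(g\Omega A)$ over $g\in\Omega_{r/3}$. By injectivity, each point lies in $g\Omega A$ for a set of $g$ of measure at most $|\Omega|$.

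Call a measure $\sigma$ *$(\delta,\kappa)$-spread* if
$$\sigma(\Omega D_y(\delta))\le\kappa|\Omega|\quad\text{for all }y\in X\text{ and all Borel }\Omega\subset\Omega_{1/2}.\tag{3.2}$$
This condition is convex in $\sigma$.

*Cutting remark.* Suppose (3.2) holds for all $\Omega\subset\Omega_\epsilon$, for some $\epsilon>0$. Then $\sigma(\Omega D_y(\delta/M))\le\kappa|\Omega|$ for every $\Omega$ on which $\|g\|\|g^{-1}\|\le M$. Indeed, partition $\Omega$ into sets $\Omega^ig_i$ with $\Omega^i\subset\Omega_\epsilon$ and $g_i\in\Omega$, and use $g_iD_y(\delta/M)\subset D_{g_iy}(\delta)$.

The next lemma loses no constant factor in $\kappa$, so it can be iterated indefinitely.

**Lemma 3.2.** There is $c\in(0,1)$ with the following property. Let $n$ be large, $\kappa\le1$, and $l\in(\log2)\mathbb N\cap[n/30,n/10]$. If $\lambda_t$ is within $\epsilon$ of an $(e^{-(1+c)n},\kappa)$-spread measure, then $\lambda_{t+l}$ is within $\epsilon+e^{-cn}$ of an $(e^{-n},\kappa+e^{-cn})$-spread measure.

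*Proof.* Put $\delta=8e^{-n}$, $\eta=e^{-n/2}$, $\vartheta=e^{-c_1l/2}$ and $r=\vartheta^{1/20}$.

*Step 1: nearly stable displacements are rare.* For $l$-regular $z$, let
$$A_z=\{z+v:v\in V_z^\perp,\ 0<\|v\|\le r,\ \|v^+\|\le\vartheta\|v\|\}.$$
For $s\in[0,1]$ we have $u_s\Omega_rA_z\subset\Omega_{3r}A^s_{u_sz}$, where
$$A_{z'}^s=\{z'+v:v\in V_{z'}^\perp,\ 0<\|v\|\le3r,\ \|v^+-sv^-\|\le9\vartheta\|v\|\}.$$
Consequently,
$$\int_{\rm regular}\lambda_t^*(\Omega_rA_z)\,d\lambda_t(z)\le\int_{r(z')\ge3r}\lambda_t^{**}(\Omega_{3r}A^s_{z'})\,d\lambda_t^{**}(z').$$
A fixed $v\ne0$ satisfies $\|v^+-sv^-\|\le9\vartheta\|v\|$ for a set of $s\in[0,1]$ of measure $O(\vartheta)$. Averaging over $s$ and using injectivity bounds the left side by $C\vartheta$.

Let $\mathcal G$ be the set of $l$-regular $z$ with $\lambda_t^*(\Omega_rA_z)\le\vartheta^{1/2}$. Then $\lambda_t(\mathcal G^c)\le C\vartheta^{1/2}+Ce^{-c_2l}$.

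*Step 2: pushing forward.* Let $\sigma$ be the given spread measure. Replacing it by $\min(\sigma,\lambda_t)$, we may assume $\sigma\le\lambda_t$. Put $\sigma'=a_l(\sigma|_{\mathcal G})$. We claim that for every $y$,
$$\sigma'(\Omega_\eta D_y(\delta))\le(\kappa+C\vartheta^{3/10})(1+e^{-n/3})|\Omega_\eta|.\tag{3.3}$$

We may assume that this set contains a point $a_lz=g_0y_0$ with $z\in\mathcal G$, $g_0\in\Omega_\eta$ and $y_0\in D_y(\delta)$. Applying (2.1) at $y_0$ gives
$$\Omega_\eta D_y(\delta)\subset\Omega'D_{a_lz}(\delta'),\qquad\Omega'=\Omega_{\eta+\delta'}\,g_0^{-1},\qquad\delta'=Ce^{-n+c_1l/100}.$$
The set $\Omega''=a_{-l}\Omega'a_l$ lies in $\Omega_{r/3}$, and $|\Omega''|\le(1+e^{-n/3})|\Omega_\eta|$.

A point $z+v$ of $a_{-l}D_{a_lz}(\delta')$ has $\|v\|\le r$ and, by regularity, $\|v^+\|\le\delta'\vartheta^2$. So either it lies in $A_z$, or $\|v\|\le\delta'\vartheta\le e^{-(1+c)n}$, provided $c\le c_1/100$. Applying (3.1) to $\Omega''A_z$ and (3.2) to $\Omega''D_z(e^{-(1+c)n})$ proves (3.3).

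*Step 3: smoothing.* Let $\sigma''$ be the average of $g^{-1}\sigma'$ over $g\in\Omega_{\eta-2\eta^2}$. Any box $\Omega_\eta\times D_y(\delta)$ whose image meets $a_l\mathcal G$ is injective, by regularity. So for $\Omega\subset\Omega_{\eta^2}$, the argument for (3.1) gives
$$\sigma''(\Omega D_y(\delta))\le\frac{|\Omega|}{|\Omega_{\eta-2\eta^2}|}\,\sigma'(\Omega_\eta D_y(\delta))\le(\kappa+e^{-cn})|\Omega|,$$
if $c$ is small. Also
$$\|\sigma''-a_l\lambda_t\|\le\epsilon+\lambda_t(\mathcal G^c)+C\eta e^{2l}\le\epsilon+e^{-cn}.$$
By the cutting remark, $u_s^-\sigma''$ is $(e^{-n},\kappa+e^{-cn})$-spread for each $s\in[0,1]$. The lemma now follows from convexity and the exact identity
$$\lambda_{t+l}=e^{-2l}\sum_{0\le i<e^{2l}}u^-_{ie^{-2l}}\,a_l\lambda_t.\qquad∎$$

**Lemma 3.3.** For all large $n$ and all $t$, the measure $\lambda_t$ is within $Ce^{-cn}$ of an $(e^{-n},Ce^{-cn})$-spread measure.

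*Proof.* Fix $t$ and $n$, and put $\epsilon=e^{-cn}$. By Lemma 2.2, there are $T\to\infty$ in $(\log2)\mathbb N$ with $a_{t-T}\nu\to\mu$.

Along this sequence, $\lambda^*_{t-T}$ converges to an absolutely continuous measure, which vanishes on orbits. So for fixed $r$, we have $\lambda^*_{t-T}(\Omega_rD_y(3\delta))\to0$ as $T\to\infty$ and $\delta\to0$, uniformly for $y$ in compact sets. Restrict $\lambda_{t-T}$ to a fixed compact set of mass at least $1-\epsilon$. By (3.1) and the cutting remark, this restriction is $(\delta,\epsilon)$-spread for all large $T$ in the sequence and all small $\delta$.

Put $n_i=(1+c)^in$. Every large $T\in(\log2)\mathbb N$ can be written as $l_0+\dots+l_{k-1}$ with $l_i\in(\log2)\mathbb N\cap[n_i/30,n_i/10]$, because the ranges of these sums overlap for large consecutive $k$. Here $k\to\infty$ as $T\to\infty$. Apply Lemma 3.2 with $n_{k-1},\dots,n_0$ in turn. The errors total at most $\epsilon+\sum_ie^{-cn_i}\le Ce^{-cn}$. ∎

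*Proof of Proposition 3.1.* By tightness, it suffices to bound the measure of the part $A$ of the exceptional set that lies in a fixed compact set. A maximal disjoint family of balls shows that $A$ is covered by at most $e^{(4+\beta)n}$ balls of radius $Ce^{-n}$.

Put $l=n/2$. After enlarging $C$, the measure $a_l\lambda_{t-l}=\int_0^1u^-_{se^{-n}}\nu_t\,ds$ gives their union mass at least $\nu_t(A)$.

Suppose one of the balls contains $a_lz$ with $z$ an $l$-regular point. By (2.1) and regularity, its preimage under $a_l$ lies in $\Omega D_z(Ce^{-c_1n/2})$, where $\Omega=a_{-l}\Omega_{Ce^{-n}}a_l$. This $\Omega$ stays in a fixed compact subset of $\mathrm{GL}_2^+$, and $|\Omega|\le Ce^{-4n}$.

Lemma 3.3 at scale $e^{-c_1n/3}$, the cutting remark and Lemma 2.3 now give
$$\nu_t(A)\le o(1)+Ce^{\beta n-cc_1n/3}.$$
Take $\beta=cc_1/4$. ∎

## 4. Sceneries

For a measure $\sigma$ on $X$, let $\sigma^y$ be its pullback to $B_y(1/2)$ under the local diffeomorphism $v\mapsto y+v$.

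**Lemma 4.1.** For every finite measure $\sigma$ and $0<r\le R\le1/10$,
$$\int\frac{\sigma^y(B_y(R))}{\nu_t^y(B_y(r))}\,d\nu_t(y)\le C(R/r)^d\sigma(X).$$

*Proof.* Exchange the roles of $y$ and $z=y+v$. By (F3), the left side is at most
$$\int\int_{B_z(2R)}\frac{d\nu_t^z(w)}{\nu_t^z(w+B_z(r/2))}\,d\sigma(z).$$
A set of diameter $r/2$ contributes at most 1 to the inner integral, and $C(R/r)^d$ such sets cover $B_z(2R)$. ∎

Let $\chi(\tau)=\max(1-\tau,0)$. For $n\ge5$, put
$$h(t,n,y)=-\log\int\chi(e^n\|v\|_y)\,d\nu_t^y(v),\qquad\bar h(t,n)=\int h(t,n,y)\,d\nu_t(y).$$
On $\{f\le R\}$, both $e^{-h}$ and $e^{h-dn}$ have $\nu_t$-integral at most $CR^C$. The first bound follows from Lemmas 4.1 and 2.1(1), and the second from Lemma 2.1(3). Since $\nu_t(f>R)\le C/R$, we obtain
$$\nu_t\{y:h(t,n,y)\notin[-\tau,dn+\tau]\}\le Ce^{-\tau/C}.\tag{4.1}$$
In particular, $|\bar h(t,n)|\le Cn$.

For a measure $\theta$ on $V_y$, put $m_y(\theta)=\int\chi(\|v\|_y)\,d\theta$. Let $\mathcal S$ be the space of pairs $(y,\theta)$, where $\theta$ is a Radon measure on $V_y$ with $0\in\operatorname{supp}\theta$ and $m_y(\theta)=1$. We give it the vague topology. Both $G$ and the dilations of $V_y$ act continuously on $\mathcal S$, by pushing forward and normalizing.

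The *scenery* at $(t,n,y)$ is the point of $\mathcal S$ obtained by dilating $\nu_t^y|_{B_y(1/10)}$ by $e^n$ and normalizing. When $y$ has law $\nu_t$, Lemma 4.1 gives
$$\mathbb E\,\theta(B_y(R))\le CR^d,\qquad\mathbb E\,\theta(B_y(1/R))^{-1}\le CR^d\qquad(R\ge1).\tag{4.2}$$
So the laws of sceneries are tight in $\mathcal S$, and the logarithms of the masses of fixed balls are uniformly integrable.

Choose $t$ and $n\ge5$ uniformly from two intervals, and then $y$ with law $\nu_t$. A *limit law* is a weak limit $Q$ of the resulting laws of sceneries, as the lengths of both intervals tend to infinity.

Every limit law is invariant under $P$ and under dilations. By Lemma 2.2, its projection to $\mathcal M$ is $\mu$. It satisfies (4.2), so $\theta$ almost surely has polynomial growth. Finally,
$$\theta\text{ is almost surely invariant under translation by }Yy,\text{ for every upper triangular }Y.\tag{4.3}$$
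Indeed, $g=1+e^{-n}Y$ satisfies $\|g\nu_t-\nu_t\|=O(e^{-n})$, and it acts in the dilated chart by $v\mapsto gv+Yy$. Apply Lemma 4.1 to $\sigma=|g\nu_t-\nu_t|$ and pass to the limit.

Define the additive cocycle $\psi_j(y,\theta)=-\log m_{a_jy}((a_j)_*\theta)$, and put $\Delta(Q)=\int\psi_1\,dQ$. On a scenery, $\psi_1$ equals $h(t+1,n,a_1y)-h(t,n,y)$. By uniform integrability,
$$\Delta(Q)=\lim\ \big(\text{average of }\bar h(t+1,n)-\bar h(t,n)\big).\tag{4.4}$$
Also, (4.2) gives $|\bar h(t+\tau,n)-\bar h(t,n)|\le C$ for $|\tau|\le1$.

## 5. Rigidity of limit laws

**Proposition 5.** Every limit law $Q$ has $\Delta(Q)\ge0$. If $\Delta(Q)=0$, then almost surely $\theta$ is a Lebesgue measure on $V_y^0$ or on $V_y$.

Let $S$ be an inner product on $V_y$. Let $Z\in V_y^*$ be a centred Gaussian with $\mathbb E Z(v)^2=S(v,v)$. Put
$$\mathcal I(\theta,S)=-\mathbb E_Z\log\int e^{Z(v)-S(v,v)/2}\,d\theta(v).$$
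Let $\Gamma=\Gamma(\theta,S,Z)$ be the covariance matrix of the probability measure proportional to $e^{Z(v)-S(v,v)/2}\theta$.

Write $\mathbb E_y$ for expectation over $Z$ and over $Q$ conditioned on $y$. Set $\Phi_y(S)=\mathbb E_y\mathcal I(\theta,S)$. Matrix norms in this section are Hilbert–Schmidt norms.

**Lemma 5.1.** For almost every $y$, the function $\Phi_y$ is $C^2$, and
$$D\Phi_y(S)[M]=\tfrac12\mathbb E_y\operatorname{tr}(\Gamma M),\qquad D^2\Phi_y(S)[M,M']=-\tfrac12\mathbb E_y\operatorname{tr}(\Gamma M\Gamma M').$$

*Proof.* First let $\sigma$ be a compactly supported probability measure on $\mathbb R^d$. Take $\theta$ to be its translate by $-x$, where $x$ has law $\sigma$. Then $\mathbb E\,\mathcal I(\theta,S)$ is the mutual information between $x$ and $Sx+Z$, and $\Gamma$ is the conditional covariance of $x$. In this setting, the two identities are the standard gradient and Hessian formulas for the Gaussian channel [GSV, PP, RPD].

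Integrated along a segment $S_\tau$ from $S$ to $S'$, they read
$$\mathbb E[\mathcal I(\theta,S')-\mathcal I(\theta,S)]=\tfrac12\int_0^1\mathbb E\operatorname{tr}\big(\Gamma_{S_\tau}(S'-S)\big)\,d\tau,$$
$$\mathbb E[\Gamma_{S'}-\Gamma_S]=-\int_0^1\mathbb E\big[\Gamma_{S_\tau}(S'-S)\Gamma_{S_\tau}\big]\,d\tau.$$
Both are unaffected by normalizing $\theta$.

Let $\zeta\ge0$ be continuous with compact support in a period chart. Apply the identities to $\zeta\nu_t$ dilated by $e^n$, and average over $t$ and $n$ with weight $\nu_t(\zeta)$. Where $\zeta>0$, the sceneries of $\zeta\nu_t$ are asymptotic to those of $\nu_t$. So their weighted laws converge to $\zeta(y)Q$.

To pass to the limit, put $W=2+\int(1+\|v\|)^{-d-1}d\theta$. Its mean is bounded, by (4.2), whose proof also applies to $\zeta\nu_t$. If $S$ is comparable to $\|\cdot\|_y^2$, then
$$\Big|\log\int e^{Z(v)-S(v,v)/2}d\theta\Big|+\|\Gamma\|\le C(|Z|^2+\log W).\tag{5.1}$$
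The first term is bounded directly. For the second, apply Jensen's inequality to $e^{S(v,v)/4}$. All the quantities involved are continuous on the closed sets $\{W\le R\}$, and they are uniformly integrable by (5.1).

The integrated identities therefore hold for $\zeta Q$. Since $\zeta$ is arbitrary, they hold conditionally on almost every $y$, first for countably many $S,S'$ and then for all by continuity. ∎

**Lemma 5.2 (convexity).** For almost every $y$, and in any linear coordinates on $V_y$, the following hold.

1. At $S=1$, we have $\mathbb E_y\Gamma=\mathbb E_y\Gamma^2$.
2. For symmetric $M$, the function $F(\tau)=\Phi_y(e^{2\tau M})$ is convex, with
$$F'(0)=\mathbb E_y\operatorname{tr}(\Gamma M),\qquad F''(0)=\mathbb E_y\|\Gamma M-M\Gamma\|^2.$$
3. If $e^{-\epsilon}S\le S'\le e^\epsilon S$, then $|\Phi_y(S)-\Phi_y(S')|\le d\epsilon/2$.

*Proof.* By dilation invariance, $\Phi_y(e^\tau S)-\Phi_y(S)$ does not depend on $S$. Differentiating in $S$ and $\tau$ gives $D\Phi_y(S)[M]+D^2\Phi_y(S)[S,M]=0$ for all $M$. This is (1).

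By Lemma 5.1 and (1),
$$F''(0)=2\,\mathbb E_y\operatorname{tr}(\Gamma M^2-\Gamma M\Gamma M)=2\,\mathbb E_y\operatorname{tr}(\Gamma^2M^2-\Gamma M\Gamma M)=\mathbb E_y\|\Gamma M-M\Gamma\|^2.$$
A change of coordinates gives $F''\ge0$ everywhere.

Finally, $\Phi_y$ is increasing because $\Gamma\ge0$. By (1), $d-\mathbb E_y\operatorname{tr}\Gamma=\mathbb E_y\|1-\Gamma\|^2\ge0$. These two facts give (3). ∎

Let $H_y=\bigoplus H_i$ be the Oseledets splitting for $\mu$, with distinct exponents $\alpha_i$. By (F4), $|\alpha_i|<1$. The Oseledets spaces of $V_y$ are the spaces $H_i^\pm$, with exponents $\alpha_i\pm1$, and three subspaces of $V_y^0$. These three correspond to strictly upper triangular, diagonal and strictly lower triangular matrices, with exponents $2$, $0$ and $-2$.

Choose measurable coordinates on $V_y$ in which all these spaces are orthogonal. Let $M$ act on each of them by its exponent. From now on, $\Gamma$ is taken at $S=1$.

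**Lemma 5.3 (product structure).** Almost surely, $\theta$ is a product of measures on the Oseledets spaces. Moreover, $\Delta(Q)=\mathbb E\operatorname{tr}(\Gamma M)$.

*Proof.* Choose measurable inner products $S_y$ uniformly comparable to $\|\cdot\|_y^2$. Invariance of $Q$ gives
$$\Phi_y(a_j^*S_{a_jy})=\Phi_{a_jy}(S_{a_jy})+\mathbb E_y\psi_j\qquad(j\in\mathbb Z).$$
By (5.1), $\Phi_y(S_y)$ is integrable, so the first term on the right is almost surely $o(|j|)$. By Birkhoff's theorem, the second is $\Delta(y)j+o(|j|)$, with the same $\Delta(y)$ as $j\to+\infty$ and as $j\to-\infty$. The mean of $\Delta(y)$ is $\Delta(Q)$.

By Oseledets' theorem, the forms $a_j^*S_{a_jy}$ and $e^{2jM}$ agree up to a factor $e^{o(|j|)}$. Lemma 5.2(3) now gives $F(j)=\Delta(y)j+o(|j|)$ in both directions.

A convex function with this property is affine. So $F'(0)=\Delta(y)$ and $F''(0)=0$. Thus, for almost every $\theta$, the matrix $\Gamma$ commutes with $M$ for almost every $Z$, and hence for all $Z$.

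As a function of $Z$, the matrix $\Gamma$ is the Hessian of the logarithm of the Laplace transform of $e^{-|v|^2/2}\theta$. This Hessian is block diagonal, so the transform factorizes. Hence $\theta$ is a product. ∎

The next lemma is a form of the Kontsevich–Forni subharmonicity formula [Fo1].

**Lemma 5.4.** Consider a $P$-invariant probability measure on pairs $(y,L)$, where $L\subset H_y$ is a subspace, that projects to $\mu$. The mean exponential growth rate of volume on $L$ under $a_t$ is nonnegative. It vanishes only if $L\in\{0,H_y\}$ almost surely.

*Proof.* The Teichmüller disc $\{a_tu_sy\}$ has hyperbolic metric $dt^2+\frac14e^{4t}ds^2$. Let $S(t,s)$ be the Hodge inner product on absolute cohomology. The period map is holomorphic, and Siegel space is Kähler and totally geodesic in the symmetric space of inner products. So $S(t,s)$ is a harmonic map into that symmetric space.

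Put $F=\frac12\log\det(S|_L)$, computed in a fixed basis of $L$. Along a geodesic $e^{2\tau N}$ through $S=1$, its second derivative is $\|\Pi N-N\Pi\|^2$, where $\Pi$ is the $S$-orthogonal projection onto $L$. Harmonicity gives
$$F_{tt}+2F_t+4e^{-4t}F_{ss}=\sum_{k=1,2}\|\Pi N_k-N_k\Pi\|^2,$$
where $2N_k=S^{-1}\partial_kS$ in an orthonormal frame of the disc.

The derivatives of $F$ at $(0,0)$ are uniformly bounded, by Cauchy's estimates in the bounded model of Siegel space. Integrate the identity at $(0,0)$. By $P$-invariance, $F_{tt}$ and $F_{ss}$ have mean zero. So the growth rate $\mathbb EF_t$ is nonnegative.

Suppose it is zero. By invariance and continuity, the right side almost surely vanishes on the whole disc. Then $\partial_k\Pi=2\Pi N_k(1-\Pi)=0$. Hence $\Pi|_{H_y}$ belongs to the space $\mathcal A_y$ of endomorphisms of $H_y$ that are self-adjoint at every point of the disc.

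The spaces $\mathcal A_y$ form a measurable $G$-invariant subbundle, and the conjugation-invariant form $\operatorname{tr}(B^2)$ is positive definite on it. By (F5), $\mathrm{Sp}(H_y)$ acts on $\mathcal A_y$ through a compact group, and therefore trivially. So $\mathcal A_y$ consists of scalars, and $\Pi|_{H_y}$ is 0 or 1. ∎

*Proof of Proposition 5.* By Lemma 5.3, write $\theta=\theta^0\times\theta^+\times\theta^-$, with $\theta^\pm=\prod_i\theta_i^\pm$ on $H_y^\pm$. Let $L\subset H_y$ be the span of $\operatorname{supp}\theta^-$. Then $L=\bigoplus L_i$ with $L_i\subset H_i$, and $L$ is $P$-equivariant.

By $U$-invariance of $Q$, for almost every $s$ the measure
$$u_s(\theta^+\times\theta^-)=\int(\theta^++sw)\times\delta_w\,d\theta^-(w)$$
is again a product. Here $\theta^++sw$ denotes a translate. These translates are therefore mutually proportional for $\theta^-$-almost every $w$, and by continuity for all $w\in\operatorname{supp}\theta^-$. The support contains 0, so each translate is proportional to $\theta^+$. Polynomial growth forces the constant to be 1. Thus $\theta^+$ is invariant under translation by $L$.

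We now compute the blocks of $\Gamma$. Let $\Pi_i^\pm$ be the orthogonal projection onto the copy of $L_i$ in $H_i^\pm$.

- On $H_i^+$, invariance gives the block $\Pi_i^++\Gamma_i'$, where $\Gamma_i'\ge0$ is the covariance transverse to $L_i$.
- On $H_i^-$, the block $\Gamma_i^-$ has range in $L_i$. Lemma 5.2(1) gives $\mathbb E\operatorname{tr}\Gamma_i^-=\mathbb E\dim L_i-\mathbb E\|\Pi_i^--\Gamma_i^-\|^2$.
- On the line of exponent 2, the block is 1, by (4.3).
- On the line of exponent $-2$, the block $\gamma$ satisfies $1-\mathbb E\gamma=\mathbb E(1-\gamma)^2$, again by Lemma 5.2(1).

Substituting into Lemma 5.3 gives
$$\Delta(Q)=2\,\mathbb E\sum_i\alpha_i\dim L_i+2\,\mathbb E(1-\gamma)^2+\sum_i(1+\alpha_i)\,\mathbb E\operatorname{tr}\Gamma_i'+\sum_i(1-\alpha_i)\,\mathbb E\|\Pi_i^--\Gamma_i^-\|^2.$$
The first term is twice the growth rate in Lemma 5.4. So all four terms are nonnegative.

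Suppose $\Delta(Q)=0$. Then $L\in\{0,H_y\}$ almost surely. Since $\Gamma_i'=0$, the measure $\theta_i^+$ is Lebesgue on $L_i$.

Since $\Gamma_i^-=\Pi_i^-$ for all $Z$, the measure $e^{-|v|^2/2}\theta_i^-$ is a multiple of a Gaussian of covariance $\Pi_i^-$. So $\theta_i^-$ has density $e^{\text{affine}}$ on $L_i$, and polynomial growth makes this density constant. The same argument applies to the line of exponent $-2$.

Together with (4.3), this shows that $\theta$ is Lebesgue on $V_y^0\oplus(\mathbb R^2\otimes L)$. ∎

## 6. Full dimension

Proposition 5 still allows the two kinds of scenery to alternate between scales. The next result excludes this over long time intervals.

**Proposition 6.1.** Let $N\to\infty$ and $T/N\to\infty$. Choose $t$ uniformly in $[-T,0]$, and $y$ with law $\nu_t$. For every $\epsilon>0$, with probability tending to 1,
$$h(t,n,y)\ge dn-3d\epsilon N\qquad\text{for all }n\in[N,2N].$$

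*Proof.* Assume $\epsilon<1$, and put $A=4d/\beta$. As reference law, take the normalization of $dt\,dn\,d\nu_t(y)$ on $|t|\le T$, $5\le n\le AN$. By (4.4) and $|\bar h|=O(N)$, all its limit laws have $\Delta=0$.

Call $(t,n,y)$ *full* if $h(t,n+1,y)-h(t,n,y)>5$, and *thin* otherwise. This difference is a continuous function of the scenery. It equals $d$ for Lebesgue measure on $V_y$, and 4 for Lebesgue measure on $V_y^0$. Proposition 5 therefore gives:

(∗) With probability $1-o(1)$, the scenery is $o(1)$-close to Lebesgue measure on $V_y$ if the triple is full, and to Lebesgue measure on $V_y^0$ if it is thin.

The same holds for any law bounded by a constant multiple of the reference law.

Let $e^{\ell(j,y)}$ be the Hodge operator norm of $a_j$ on $V_y^\perp$. By symplecticity and (F4), $\ell(j,y)\ge j$ and $0\le\ell(j+1,y)-\ell(j,y)\le2$. The map
$$R_j(t,n,y)=(t+j,\ n-\ell(j,y),\ a_jy)$$
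preserves $dt\,dn\,d\nu_t(y)$.

*Step 1: fullness propagates.* Let $0\le j\le\epsilon N/10$. Consider the triples with $n\ge\epsilon N$ and $t+j\le T$ that are full and have thin image under $R_j$. We claim that they have reference probability $o(1)$, uniformly in $j$.

Fix $\eta>0$. By tightness, choose compact sets $K\subset X$ and $\mathcal C\subset\mathcal S$ such that, outside probability $\eta$, we have $y\in K$ and the scenery at $R_j(t,n,y)$ lies in $\mathcal C$. Call such points $y$ *good*, for the given $t$ and $n$. By Lemma 4.1, outside probability $O(\eta)$, good points carry at least half of the mass of $y+B_y(e^{-n})$. The constants below may depend on $\eta$.

Let $y$ be good and full, and put $m=n-\ell(j,y)$. There is a unit functional $\xi$ on $V_y$ with $\|a_jv^\perp\|\ge ce^{\ell(j,y)}|\xi(v)|$ for all $v$. By (∗), outside probability $o(1)$, two thirds of the mass of the ball has $|\xi(v)|\ge ce^{-n}$. So there is a good point $y'=y+v$ with
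$$\|v\|\le e^{-n},\qquad ce^{-m}\le\|a_jv^\perp\|\le Ce^{-m}.$$

Write $v=Yy+v^\perp$ and put $s=e^{2j}Y_{12}=o(1)$. Sliding along the horocycle cancels the only expanded entry of $Y$:
$$z:=u_{-s}a_jy'=a_jy+v',\qquad v'=u_{-s}a_jv^\perp+Y'a_jy,$$
where $\|Y'\|\le C(e^{-n}+e^{4j-2n})\le Ce^{-m}$. Thus $\|v'\|\le Ce^{-m}$, and $v'$ is at distance at least $ce^{-m}$ from $V^0_{a_jy}$.

The spaces $V_y^\perp$ and $V_{y'}^\perp$ are $Ce^{-n}$-close, and $a_j$ has norm at most $e^{2j}$. So $|\ell(j,y')-\ell(j,y)|\le C$. Since $y'$ is good, balls about $a_jy'$ of radii $c'e^{-m}$ and $C'e^{-m}$ have comparable $\nu_{t+j}$-mass, for any fixed $c'<C'$. By $U$-invariance, the same holds at $z$.

Choose $C'$ so that the larger ball about $z$ contains $a_jy+B_{a_jy}(e^{-m})$, and choose $c'$ small. Then the scenery at $R_j(t,n,y)$ gives a definite mass to a bounded set at a definite distance from $V^0$. By (∗), this happens for a thin triple only with probability $o(1)$. Letting $\eta\to0$ proves the claim.

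*Step 2: a full triple has nearly maximal $h$.* Choose $(t,y)$ as in the statement, and independently choose $n$ uniformly in $[2N,AN]$. Put $J=\lfloor\epsilon N/10\rfloor$, and define
$$\ell_0=0,\qquad\ell_{qJ+j}=\ell_{qJ}+\ell(j,a_{qJ}y)\quad(0\le j\le J),\qquad\mathbf z_j=(t+j,\ n-\ell_j,\ a_jy).$$
Let $j_*\le AN$ be the first $j$ with $n-\ell_j<\epsilon N$.

On the event $j<j_*$, the law of $\mathbf z_j$ is bounded by a constant multiple of the reference law. A bounded number of applications of Step 1 gives, uniformly in $j$,
$$\mathbb P(\mathbf z_0\text{ full},\ j<j_*,\ \mathbf z_j\text{ thin})=o(1).$$

The increment $h(\mathbf z_j)-h(\mathbf z_{j+1})$ depends continuously on the scenery at $\mathbf z_j$ and on $\ell_{j+1}-\ell_j\in[0,2]$. It is uniformly integrable, by (4.2). For Lebesgue measure on $V$, it equals
$$d(\ell_{j+1}-\ell_j)+w(a_jy)-w(a_{j+1}y),\qquad w(y):=-\log m_y(\mathrm{vol}).$$
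Sum over $j<j_*$ and use (∗). On the event that $\mathbf z_0$ is full, we obtain, in probability,
$$h(\mathbf z_0)=h(\mathbf z_{j_*})+d\ell_{j_*}+w(y)-w(a_{j_*}y)+o(N).$$

The variables $w(a_jy)$ are tight and have bounded increments, so $\max_{j\le AN}|w(a_jy)|=o(N)$ in probability. Also $h(\mathbf z_{j_*})\ge\min_{j\le AN}h(t+j,5,a_jy)\ge-o(N)$, by (4.1). Hence, outside probability $o(1)$,
$$(t,n,y)\text{ full}\ \Longrightarrow\ h(t,n,y)\ge dn-2d\epsilon N.\tag{6.1}$$

*Step 3: full scales exist.* Let $\mathcal F$ be the set of $n\in[2N,AN]$ for which $(t,n,y)$ is full. By Proposition 3.1, (4.1) and (∗), with probability $1-o(1)$,
$$(4+\beta)AN-2dN-o(N)\le\int_{2N}^{AN}\big(h(t,n+1,y)-h(t,n,y)\big)\,dn\le4AN+d|\mathcal F|+o(N).$$
So $|\mathcal F|\ge N$. By Fubini, with probability $1-o(1)$ some $n\in\mathcal F$ satisfies the conclusion of (6.1).

Finally, Lemma 4.1 and a union bound over integer scales show that, with probability $1-o(1)$,
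$$h(t,n,y)-h(t,n',y)\le d(n-n')+O(\log N)\qquad(5\le n'\le n\le AN).$$
This transfers the bound to every $n'\in[N,2N]$. ∎

The inequality $\Delta\ge0$ now carries this information from most times to the single time 0.

**Proposition 6.2.** Along some sequence $n\to\infty$, we have $h(0,n,y)/n\to d$ in $\nu_0$-probability.

*Proof.* Put $\Psi_N(t)=\frac1N\int_N^{2N}(\bar h(t,n)-dn)\,dn$. By Proposition 6.1 and (4.1), the average of $\Psi_N$ over $[-T,0]$ is $o(N)$ whenever $N\to\infty$ and $T/N\to\infty$.

It follows that for each $\epsilon>0$ there is a fixed $K$ such that, for all large $N$, some $t_N\in[-KN,0]$ has $\Psi_N(t_N)\ge-\epsilon N$. Otherwise a diagonal sequence would contradict the preceding statement.

We claim that $\Psi_N(0)\ge\Psi_N(t_N)-o(N)$. This is clear along subsequences where $t_N$ is bounded. Where $t_N\to-\infty$, apply (4.4) and $\Delta\ge0$ to the limit laws of the intervals $[t_N,0]$ and $[N,2N]$. The loss is $o(|t_N|)=o(N)$.

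Since $\epsilon$ is arbitrary, $\Psi_N(0)\ge-o(N)$. So some $n\in[N,2N]$ has $\bar h(0,n)\ge dn-o(n)$. The upper tail bound in (4.1) gives convergence in probability. ∎

## 7. Large dimension forces equidistribution

We now prove Theorem 4, by the argument of Venkatesh and Sanchez. Fix $\varphi\in C_c^\infty(\mathcal M)$. For $n$ in the sequence of Proposition 6.2, put $T=e^{n/3}$ and
$$F_n=\frac1T\int_0^T\varphi\circ u_s\,ds-\mu(\varphi).$$
By (F3), $F_n$ varies by $O(T^2e^{-n})=o(1)$ on balls of radius $e^{-n}$.

Fix $\epsilon>0$ and a compact set $K\subset X$. By (F6) and Chebyshev's inequality, the $e^{-n}$-neighbourhood of $A_n=K\cap\{|F_n|>\epsilon\}$ has volume $O(e^{-\kappa_0n/3})$. So $A_n$ is covered by $O(e^{(d-\kappa_0/3)n})$ balls of radius $e^{-n}/8$.

If such a ball contains a point $y$ with $h(0,n,y)\ge(d-\kappa_0/4)n$, its $\nu_0$-mass is at most $2e^{-(d-\kappa_0/4)n}$. By Proposition 6.2, the points that fail this inequality have total mass $o(1)$. Hence $\nu_0(A_n)\to0$.

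The functions $F_n$ are uniformly bounded, so $\int F_n\,d\nu_0\to0$. By $U$-invariance, this integral equals $\nu_0(\varphi)-\mu(\varphi)$ for every $n$. Therefore $\int_0^1a_\tau\nu\,d\tau=\mu$. Since $\mu$ is $U$-ergodic, $a_\tau\nu=\mu$ for almost every $\tau$, and so $\nu=\mu$. ∎

## 8. Proofs of the corollaries

Suppose a surface $(S,\omega)$ has an involution $\iota$ with $\iota^*\omega=-\omega$ that fixes every singular or marked point. Then its orbit closure has no rel. Indeed, the tangent space lies in the $(-1)$-eigenspace of $\iota$, while $\iota$ acts trivially on the kernel of the map to absolute cohomology.

*Proof of Corollary 2.* Convergence of the circle averages of $x$ to $\mu_{\mathcal M}$ implies the stated asymptotics, by the Eskin–Masur argument ([EMa]; see also [EMWM, CWY]). So Theorem 1 gives the first assertion. The stratum $\mathcal H(2g-2)$ has no rel because there is only one singular point.

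For a polygon as in the statement, rotation by $\pi$ is central in the dihedral group of the unfolding. Since every $q$ is even, it belongs to the subgroup generated by the two reflections at each vertex. It therefore acts as an involution that negates $\omega$ and fixes every point above a vertex. ∎

*Proof of Corollary 3.* Calderon and Farre lift twist tori to the bundle of unit-length measured laminations. Their conjugacy sends the uniform measure on the lift of $\mathbb T(e^t)$ to $a_t\sigma$, where $\sigma$ is a fixed $U$-invariant probability measure on the principal stratum of quadratic differentials [CF].

Up to finite covers, orientation double covers identify this stratum with a locus of translation surfaces. All zeros are simple, so the deck involution fixes every singular point, and this locus has no rel. By Theorem 1, $a_t\sigma$ converges to a $G$-invariant probability measure on the stratum.

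By [CF, Theorem 1.3], convergence to such a measure pulls back under the conjugacy. So the lifted twist tori converge as $t\to\infty$, with no exceptional times. By [CF, Theorem 1.2], their limit along a set of times of density one is the normalized Mirzakhani measure. This is therefore the full limit, and it projects to $b_g^{-1}B\,d\mathrm{vol}_{WP}$. ∎
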